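\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theoremmain}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Torus extensions and Anosov flows]
{Spectral Gap and Exponential Mixing for Torus Extensions over Hyperbolic Maps and for Anosov Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

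\begin{document}

\begin{abstract}
Let $F(x,y)=(Tx,y+\tau(x))$ be a $C^\infty$ torus extension of an expanding map or of a transitive Anosov diffeomorphism, in any dimension. We prove a dichotomy. Either a nontrivial linear combination of the components of $d\tau$ equals $T^*\beta-\beta$ for a closed form $\beta$, or, over every equilibrium state with H\"older potential, $F$ mixes exponentially and its transfer operator has a spectral gap on a Hilbert space of distributions. No bunching, conformality or doubling condition is imposed. The same proof shows that a transitive $C^\infty$ Anosov flow whose strong stable and unstable bundles are not jointly integrable mixes exponentially for every such equilibrium state. This proves the Bowen--Ruelle conjecture for smooth flows, except for suspensions of Anosov diffeomorphisms that fix a nonzero first cohomology class. No such diffeomorphism is known.
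\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns the rate of mixing of skew products $F(x,y)=(Tx,y+\tau(x))$ on $M\times\TT^\ell$. When $T$ is a smooth expanding map of a torus, equipped with its smooth invariant measure, Chen and Hu \cite{CH} proved that either $\tau$ is an essential coboundary or the transfer operator of $F$ has a spectral gap. We extend this dichotomy to all equilibrium states with H\"older potentials, to all transitive Anosov diffeomorphisms in the base, and to Anosov flows. All systems are $C^\infty$, and there is no restriction on dimensions or on the regularity of the invariant foliations.

For expanding bases, exponential mixing of compact group extensions goes back to Dolgopyat \cite{D02}. Later work allows countably many branches, discontinuities, lower regularity, or a partially hyperbolic base; see \cite{AGY}, \cite{BE}, \cite{BW}, \cite{CF}. Those four papers deal with absolutely continuous measures. For singular measures the usual cancellation argument needs a doubling property, which is problematic for non-conformal maps; see the discussion by Gou\"ezel \cite{G}.

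For Anosov flows, the Bowen--Ruelle conjecture asserts that topological mixing implies exponential mixing. Dolgopyat \cite{D98} obtained exponential mixing when the strong foliations are $C^1$ and not jointly integrable and the measure is doubling. Liverani \cite{L} treated contact flows with their volume, and Butterley and War \cite{BW} the SRB measure when the stable bundle is $C^{1+}$. The closest earlier result is that of Tsujii and Zhang \cite{TZ}. Building on \cite{T}, they proved the conjecture for $C^\infty$ flows in dimension three. To our knowledge, all previous results in higher dimensions, for flows or for extensions of Anosov diffeomorphisms, assume additional structure.

Our method is to estimate a single oscillatory integral whose phase is the temporal distance. This phase is only H\"older continuous. However, on small cylinders it lies extremely close to a fixed finite-dimensional space of functions, built from jets of stable manifolds. We show that along most orbits the functions of this space shrink in a regular way. A counting argument then shows that only a sparse set of phases can fail to produce cancellation. Finally, a unique continuation argument shows that the temporal distance cannot concentrate on a sparse set unless the system is integrable.

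Several ideas are borrowed. The use of jets of stable manifolds extends the templates of \cite{T}, \cite{TZ}. Deducing exponential mixing from Fourier decay outside a sparse set, together with non-concentration, is the strategy of Khalil \cite{K} for locally symmetric spaces; see also \cite{BKS}. Our counting is a nonlinear version of the Erd\H{o}s--Kahane argument (see \cite{PSS}), and the bilinear estimate it yields is a fractal uncertainty principle in the spirit of \cite{DJ}. The unique continuation step adapts the Fourier proof, due to Hurder and Katok \cite{HK}, of the regularity lemma in \cite{LMM}. The main new ingredient is Lemma~\ref{Lkey}, which takes the place of normal forms, bounded distortion and doubling.

The results are stated in Section~2, and standard facts are collected in Section~3. Section~4 derives the theorems from Propositions~\ref{P1} and~\ref{P2}. These are proved in Section~5, using Lemma~\ref{Lkey}, whose proof occupies Section~6.

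\section{Statement of results.}

All manifolds are closed and connected. We consider three cases.
\begin{itemize}
\item[(E)] $T:M\to M$ is a $C^\infty$ expanding map.
\item[(D)] $T:M\to M$ is a transitive $C^\infty$ Anosov diffeomorphism.
\item[(F)] $g^t:X\to X$ is a transitive $C^\infty$ Anosov flow.
\end{itemize}
In cases (E) and (D) we fix $\tau\in C^\infty(M,\TT^\ell)$ and put
\[
X=M\times \TT^\ell,\qquad F(x,y)=(Tx,y+\tau(x)).
\]
An \emph{equilibrium measure} $\bar\mu$ on $X$ is then the product of Haar measure with an equilibrium state of $T$ for a H\"older potential. In case (F) it is an equilibrium state of the flow for a H\"older potential. We call $\bar\mu$ \emph{exponentially mixing} if for each $\kappa\in(0,1]$ there are $C>0$ and $\rho<1$ such that
\[
\Big|\int \phi\cdot \psi\circ F^n\,d\bar\mu-\int\phi\,d\bar\mu\int\psi\,d\bar\mu\Big|\le C\rho^n\|\phi\|_{C^\kappa}\|\psi\|_{C^\kappa}
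\]
for all $\phi,\psi\in C^\kappa(X)$ and $n\ge0$. For flows, $g^t$ and $\rho^t$ replace $F^n$ and $\rho^n$.

The \emph{transfer operator} $F_*$ acts on distributions as the dual of $\phi\mapsto\phi\circ F$. It has a \emph{spectral gap} on an invariant space if its spectrum there consists of the simple eigenvalue $1$ and a compact subset of the open unit disc.

\begin{definition}
The skew product $F$ is \emph{integrable} if there are $v\in\RR^\ell\setminus\{0\}$ and a smooth closed $1$-form $\beta$ on $M$ with
\[
v\cdot d\tau=T^*\beta-\beta .
\]
The flow $g^t$ is \emph{integrable} if the $1$-form that vanishes on $E^s\oplus E^u$ and equals $1$ on the generator is smooth and closed.
\end{definition}

\begin{theoremmain}\label{T1}
In cases {\rm(E)} and {\rm(D)}, exactly one of the following holds.
\begin{enumerate}
\item $F$ is integrable, and no equilibrium measure is exponentially mixing.
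\item Every equilibrium measure $\bar\mu$ is exponentially mixing. Moreover, for each $\kappa>0$ there is an $F_*$-invariant Hilbert space $\CH\subset\mathcal D'(X)$, containing $\phi\bar\mu$ for all $\phi\in C^\kappa(X)$, on which $F_*$ has a spectral gap.
\end{enumerate}
\end{theoremmain}

\begin{remark}
Suppose that $\tau$ lifts to $\RR^\ell$ and that $T^*$ fixes no nonzero class in $H^1(M,\RR)$. The second condition holds for expanding maps and for Anosov diffeomorphisms of infranilmanifolds. Then $\beta$ must be exact, so $F$ is integrable exactly when some $v\cdot\tau$ is cohomologous to a constant. This is the essential coboundary condition of \cite{CH}. Thus Theorem~1 of \cite{CH} is the case of Theorem~\ref{T1} in which $T$ is expanding, $M=\TT^d$, $\tau$ lifts and $\bar\mu$ is smooth. The space in \cite{CH} is an explicit product of Sobolev spaces, whereas ours is defined from the dynamics, once exponential mixing is known.
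\end{remark}

\begin{theoremmain}\label{T2}
In case {\rm(F)}, either the flow is integrable and no equilibrium measure is exponentially mixing, or every equilibrium measure is exponentially mixing. In particular the latter holds whenever $E^s$ and $E^u$ are not jointly integrable.
\end{theoremmain}

\begin{cor}\label{Cor}
A topologically mixing $C^\infty$ Anosov flow is exponentially mixing for all equilibrium measures, unless it has a global cross-section $M$ whose return map fixes a nonzero class in $H^1(M,\RR)$. The Bowen--Ruelle conjecture for $C^\infty$ flows is equivalent to the assertion that no transitive $C^\infty$ Anosov diffeomorphism fixes such a class.
\end{cor}

We do not settle this last, topological, assertion. It would follow from the conjectured classification of Anosov diffeomorphisms. Our proof also gives no explicit rate of mixing.

\begin{remark}
The dichotomy fails for H\"older cocycles, so it cannot follow from the symbolic model alone. Let $Tx=3x$ on $\TT$ and $\tau(x)=\mathsf c(2\operatorname{dist}(x,\ZZ))$, where $\mathsf c$ is the Cantor function. The real function $\tau$ takes different values at the two fixed points, so it is not cohomologous to a constant. But $2^k\tau\in\ZZ$ outside a set of Lebesgue measure $(2/3)^k$. Hence the autocorrelation of $e^{2\pi i2^ky}$ is at least $1/2$ up to time $(3/2)^k/4$.
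\end{remark}

\section{Coding and Temporal Distance: Preliminaries}

The facts recalled here are standard; see \cite{B}, \cite{BR}, \cite{PP}, \cite{R}. The letter $C$ denotes constants that may change, and $\theta<1$ is a fixed number close enough to $1$.

\subsection{Coding}
In cases (E) and (D) put $g^t(x,y)=(x,y+t)$ for $t\in\RR^\ell$. In case (F) put $\ell=1$. A fine Markov partition, or family of Markov sections, gives a mixing two-sided subshift of finite type $(\Sigma,\sigma)$ and H\"older maps $p:\Sigma\to X$ and $\tau:\Sigma\to\RR^\ell$.

For skew products, $p(x)=(\pi x,0)$ with $\pi$ the coding map, $\tau$ is the cocycle lifted on each rectangle, and we set $F_x=g^{-\tau(x)}F$. For flows, $p(x)$ is the coded point of a section, $\tau$ is the return time, and $F_x=g^{\tau(x)}$. In all cases $F_xp(x)=p(\sigma x)$, and every point of $X$ is $g^tp(x)$ with $t$ bounded. The measure $\bar\mu$ comes from a Gibbs measure $\mu$ on $\Sigma$.

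Write $x=su$, with \emph{past} $s=(x_k)_{k<0}$ and \emph{future} $u=(x_k)_{k\ge0}\in\Sigma^+$. A word $w=w_0\dots w_n$, and its cylinder $[w]\subset\Sigma^+$, have \emph{depth} $|w|=n$. The cylinder of depth $j$ containing $u$ is $[u]_j$. An \emph{$N$-descendant} of a cylinder is a subcylinder that is $N$ levels deeper.

There is $p_0>0$ such that adding an admissible letter at either end of a word multiplies its measure by at least $p_0$. If $\mu_w$ is $\mu$ conditioned on $u\in[w]$, with marginals $\mu_w^-$ on pasts and $\mu_w^+$ on futures, then
\begin{equation}\label{prod}
d\mu_w=(1+O(\theta^{|w|}))\,d\mu_w^-\,d\mu_w^+ .
\end{equation}

\begin{lemma}\label{Lpor}
Suppose that some subcylinders of $[w]$ are marked, and that an $N$-descendant is chosen in each of them. The points that lie in at least $q$ marked cylinders and in no chosen descendant have $\mu^+_w$-measure at most $(1-p_0^N)^{q/N}$. The same holds for pasts.
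\end{lemma}

\begin{proof}
Read the letters of the point in order. Stop at the first marked cylinder, then at the first marked cylinder at least $N$ levels deeper, and so on. There are at least $q/N$ stops. At each one the conditional probability of missing the chosen descendant is at most $1-p_0^N$.
\end{proof}

\subsection{Temporal distance}
For futures $u,u'$ with $u_0=u'_0$ and admissible pasts $s,s'$, put
\[
\Delta(s,s';u,u')=\sum_{k\in\ZZ}\big[\tau\sigma^k(su)-\tau\sigma^k(s'u)-\tau\sigma^k(su')+\tau\sigma^k(s'u')\big].
\]
This is an additive cocycle in $(s,s')$ and in $(u,u')$. It is unchanged if the four sequences are shifted, or if a H\"older coboundary is added to $\tau$. For $b\in\RR^\ell$ define a pseudometric on pasts, and its diameter, by
\[
d^b_w(s,s')=\sup_{u,u'\in[w]}|b\cdot\Delta(s,s';u,u')|,\qquad I_b(w)=\sup_{s,s'}d_w^b(s,s')\le C|b|\theta^{|w|}.
\]

In cases (D) and (F), $X$ carries strong foliations $W^s$ and $W^u$, invariant under all $F_x$ and $g^t$. Their local leaves are uniformly $C^\infty$. They depend H\"older continuously on the point in every $C^k$ norm, with an exponent that, by interpolation, does not depend on $k$. We write $W^{cu}$ for the saturation of $W^u$ by $g^t$. If we start at $p(su)$ and follow local stable and unstable leaves over the quadrilateral $su,s'u,s'u',su'$, we return to $g^{\pm\Delta}p(su)$.

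\subsection{Unstable discs}
In case (E), ``unstable leaf'' will mean $M$, on which $F_x$ acts as $T$ and $g^t$ acts trivially. Inverse branches are then selected by the coding.

Use an adapted metric. Let $W_x$ be the disc of a fixed small radius about $p(x)$ in its unstable leaf, identified with the unit ball by exponential coordinates. For $x=su$ and $u'\in[u]_0$, let $e_x(u')$ be the point of $W_x$ of the form $g^tp(su')$ with $t$ small. The partition is so fine that this point lies in $\frac12W_x$. The maps $e_x$ intertwine $\sigma$ and $F_x$, and $F_x^{-1}W_{\sigma x}\subset W_x$. Rectangles have nonempty interior, so there are $\lambda<1<\Lambda$ such that
\begin{equation}\label{ball}
e_x([w])\text{ has diameter at most }C\lambda^{|w|}\text{ and contains a ball of radius }C^{-1}\Lambda^{-|w|}.
\end{equation}

Consider a vector bundle on which the $F_x$ act invertibly, the bundle and the action being uniformly smooth along unstable leaves. A section $\phi=\phi_0$ over $W_x$ has push-forwards $\phi_j$ over $W_{\sigma^jx}$. In trivializations, $\phi_{j+1}=A_j\cdot\phi_j\circ h_j$ with $h_j(0)=0$. Let $\|\cdot\|_k$ be the $C^k$ norm on the disc and $J^R$ the $R$-jet at its centre. For $0\le R<k$,
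\begin{align}
\|\phi_{j+N}\|_k&\le C_k\Gamma^N\big(\lambda^{RN}\|\phi_j\|_k+|J^R\phi_j|\big),\label{up}\\
|J^R\phi_j|&\le C_R(\Gamma\Lambda^R)^N|J^R\phi_{j+N}|.\label{down}
\end{align}
Here $\Gamma$ is any number larger than $\sup\|A_j^{\pm1}\|_0$. In particular it is independent of $k$ and $R$, while $\lambda$ and $\Lambda$ are independent of the bundle.

Indeed, an $N$-fold composition of the $h_j$ has $C^k$ norm at most $C_k\lambda^N$, and the corresponding product of weights has $C^k$ norm at most $C_k\Gamma^N$. Splitting $\phi_j$ into its Taylor polynomial and the remainder gives \eqref{up}. The action on $R$-jets is block triangular, and the inverses of its diagonal blocks have norm at most $\sup\|A_j^{-1}\|_0\Lambda^R$. This gives \eqref{down}.

\subsection{Twisted transfer operators}
Let $\tau^+$ be a H\"older function of the future that is cohomologous to $\tau$, and positive in case (F). Let $\CL$ be the transfer operator of $(\Sigma^+,\sigma,\mu)$, so that $\CL1=1$, and put $\CL_bf=\CL(e^{ib\cdot\tau^+}f)$. With $|\cdot|_\theta$ the usual Lipschitz seminorm, set
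\[
\|f\|_\theta=\|f\|_\infty+|f|_\theta,\qquad\|f\|_{(b)}=\|f\|_\infty+|f|_\theta/(1+|b|).
\]
For real $b$ and some $\rho_0<1$,
\begin{equation}\label{LY}
|\CL_b^kf|_\theta\le C(1+|b|)\|f\|_\infty+\theta^k|f|_\theta,\qquad
\|\CL^kf\|_\infty\le\|f\|_{L^1}+C\rho_0^k\|f\|_\theta .
\end{equation}
The spectral radius of $\CL_b$ is less than $1$ unless $e^{ib\cdot\tau^+}=c\,f\circ\sigma/f$ for a constant $c$ and a unimodular H\"older function $f$ \cite[Chapter~4]{PP}.

For flows we use the following criterion of Pollicott and Dolgopyat (\cite{Po}, \cite{D98}; see also \cite[Section~3]{TZ}). Suppose that $\CL_b$ has spectral radius less than $1$ for all real $b\neq0$. Suppose also that there are $C,a_0>0$ and $\rho<1$ with $\|\CL_z^k\|_\theta\le|z|^C\rho^k$ for all $k$, whenever $|\operatorname{Im}z|\le a_0$ and $|\operatorname{Re}z|$ is large. Then $\bar\mu$ is exponentially mixing.

\section{Spectral Gap and Integrability: Proof of the Theorems}

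\subsection{Two propositions}
Fix a point $u_w$ in each cylinder $[w]$ and put
\[
\Phi_w^b(s,s')=\int e^{ib\cdot\Delta(s,s';u,u_w)}\,d\mu_w^+(u).
\]

\begin{prop}\label{P1}
Suppose the system is not integrable. There are $A,c_0>0$ with the following property. For all large $n$, every unit vector $v$, and all words $w$ of depth $n$ outside a set of total measure $e^{-c_0n}$, each $d^v_w$-ball of radius $e^{-An}$ has $\mu^-_w$-measure at most $e^{-c_0n}$.
\end{prop}

\begin{prop}\label{P2}
For all $A,\delta>0$ there is $\ve>0$ with the following property. For all large $n$, all words $w$ of depth $n$ outside a set of total measure $e^{-\ve n}$, all $|b|\le e^{An}$ and all $s'$, the set
\[
\{s:|\Phi^b_w(s,s')|\ge2e^{-\ve n}\}
\]
is covered by at most $e^{\delta n}$ balls of radius $2$ for $d^b_w$.
\end{prop}

Both are proved in Section~5.

\subsection{Decay of the twisted operators}

\begin{lemma}\label{Ldol}
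Suppose the system is not integrable. Then $\CL_b$ has spectral radius less than $1$ for every $b\in\RR^\ell\setminus\{0\}$. Moreover, there are $C_1,\gamma>0$ such that $\|\CL_b^k\|_{(b)}\le|b|^{-\gamma}$ whenever $|b|$ is large and $k\ge C_1\log|b|$.
\end{lemma}

\begin{proof}
If $e^{ib\cdot\tau^+}=c\,f\circ\sigma/f$, then telescoping gives $b\cdot\Delta\in2\pi\ZZ$. Hence $d_w^b\equiv0$ for long $w$, contrary to Proposition~\ref{P1}. This proves the first assertion.

For large $|b|$ let $n=\lfloor A^{-1}\log(|b|/2)\rfloor$, with $A$ from Proposition~\ref{P1}. Then $2e^{An}\le|b|\le e^{(A+1)n}$. Apply Proposition~\ref{P2} with the parameters $A+1$ and $c_0/2$. For non-exceptional $w$, each ball of the resulting cover has measure at most $e^{-c_0n}$. So, for some $\ve>0$,
\begin{equation}\label{osc}
\sum_{|w|=n}\mu[w]\iint|\Phi^b_w|\,d\mu_w^-\,d\mu_w^-\le Ce^{-\ve n}.
\end{equation}

Let $q$ be a fixed multiple of $n$ with $|b|\theta^q\le e^{-n}$, and let $P=\sum_{k=-q}^{-1}\tau^+\circ\sigma^k$. If $f,h$ are functions on $\Sigma^+$ with $\|f\|_{(b)}\le1$ and $|h|\le1$, then
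\[
\int h\,\CL_b^qf\,d\mu=\sum_{|w|=n}\mu[w]\int f(\sigma^{-q}su)\,e^{ib\cdot P(su)}h(u)\,d\mu_w .
\]
For $u\in[w]$, the factor $f(\sigma^{-q}su)$ depends only on $s$, up to $O(e^{-n})$. For any fixed past $s_w$,
\[
P(su)=P(su_w)+P(s_wu)-P(s_wu_w)+\Delta(s,s_w;u,u_w)+O(\theta^q).
\]
By \eqref{prod}, the integral against $\mu_w$ therefore equals
\[
\iint f_1(s)h_1(u)e^{ib\cdot\Delta(s,s_w;u,u_w)}\,d\mu_w^-\,d\mu_w^++O(e^{-n}+\theta^n),\qquad |f_1|,|h_1|\le1 .
\]
By the Cauchy--Schwarz inequality in $u$, the squared modulus of this double integral is at most $\iint|\Phi_w^b|\,d\mu_w^-d\mu_w^-$. Thus \eqref{osc} gives $\|\CL_b^qf\|_{L^1}\le C|b|^{-2\gamma}$ for some $\gamma>0$.

Now use $|\CL_b^{q+k}f|\le\CL^k|\CL_b^qf|$ and \eqref{LY}, with $k$ a large multiple of $\log|b|$. We get first $\|\CL_b^{q+k}f\|_\infty\le C|b|^{-2\gamma}$, and then $\|\CL_b^{q+2k}f\|_{(b)}\le C|b|^{-2\gamma}$. The powers of $\CL_b$ are uniformly bounded in $\|\cdot\|_{(b)}$, so the lemma follows.
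\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
Suppose $F$ is not integrable. Iterating Lemma~\ref{Ldol} gives $\rho<1$ with $\|\CL_b^k\|_\theta\le C|b|^C\rho^k$ for all $k$ and all nonzero $b\in2\pi\ZZ^\ell$.

Expand smooth $\phi,\psi$ in Fourier series along the fibres, and absorb the coboundary $\tau-\tau^+$ in the coefficients. Writing $S_k$ for Birkhoff sums, we get
\[
\int\phi\cdot\psi\circ F^k\,d\bar\mu=\sum_{b\in2\pi\ZZ^\ell}\int f_b\cdot h_b\circ\sigma^k\cdot e^{ib\cdot S_k\tau^+}d\mu ,
\]
where the H\"older norms of $f_b,h_b$ on $\Sigma$ decay faster than any power of $|b|$. The term $b=0$ converges exponentially to $\int\phi\,d\bar\mu\int\psi\,d\bar\mu$.

For $b\ne0$, replace $f_b,h_b$ by functions of the coordinates $\ge-j$, at a cost $C\theta^j\|f_b\|_\theta\|h_b\|_\theta$. After composing with $\sigma^j$, the term becomes $\int h'\CL_b^kf'\,d\mu$, where
\[
f'=e^{-ib\cdot S_j\tau^+}f_b\circ\sigma^j,\qquad h'=e^{ib\cdot S_j\tau^+}h_b\circ\sigma^j,\qquad\|f'\|_\theta\le C|b|\theta^{-j}\|f_b\|_\theta .
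\]
Taking $j$ a small multiple of $k$ gives exponential decay, with constants controlled by a fixed $C^m$ norm of $\phi$ and $\psi$. Mollification extends it to $C^\kappa$ observables, with some rate $\rho_\kappa<1$.

Choose $\rho_1\in(\rho_\kappa,1)$ and a Sobolev space $H^m(X)\subset C^1(X)$. Let $\CH$ consist of the $\omega\in H^{-m}(X)$ for which
\[
\|\omega\|_\CH^2=|\omega(1)|^2+\sum_{k\ge0}\rho_1^{-2k}\|F_*^k(\omega-\omega(1)\bar\mu)\|^2_{H^{-m}}
\]
is finite. This is a Hilbert space, and it contains $C^\kappa(X)\bar\mu$ by exponential mixing. The operator $F_*$ fixes $\bar\mu$ and has norm at most $\rho_1$ on the invariant complement $\{\omega(1)=0\}$. This proves (2).

Suppose now that $F$ is integrable, with $|v|=1$. The closed form $\omega=v\cdot dy-\beta$ is $F$-invariant. Up to the differential of a function on $M$, it is a real combination of $m$ closed forms with integral periods, namely the $dy_i$ and forms on $M$. By Dirichlet's theorem, for each large $Q$ there are an integer $1\le q\le Q^m$ and a smooth map $\vartheta:X\to\TT$ with $q\omega=d\vartheta+O(1/Q)$.

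The function $\phi=e^{2\pi i\vartheta}$ has $C^1$ norm $O(Q^m)$. Its mean is zero, since on each fibre it is a multiple of a nontrivial character. Also $\phi\circ F=c\phi+O(1/Q)$ with $|c|=1$. So the correlation of $\phi$ and $\bar\phi$ at time $\lfloor\sqrt Q\rfloor$ has modulus tending to $1$, which excludes exponential mixing. \qed

\subsection{Proof of Theorem~\ref{T2} and Corollary~\ref{Cor}}
Suppose the flow is not integrable. For large real $b$ put $k=\lceil2C_1\log|b|\rceil$. On the disc $|z-b|\le1$ the function $\log\|\CL_z^k\|_{(b)}$ is subharmonic and at most $C\log|b|$. On the real diameter it is at most $-\gamma\log|b|+C$. By the two-constants theorem it is at most $-\frac\gamma2\log|b|$ at $z=b+ia$, $|a|\le a_0$, with $a_0>0$ independent of $b$. Iteration verifies the criterion of Section~3.4.

If the flow is integrable, with closed form $\omega$, construct $\phi$ as in the preceding proof. Then $\phi\circ g^t=e^{2\pi iqt}\phi+O(t/Q)$. Taking $t=1/(2q)$ shows that the mean of $\phi$ is $O(1/Q)$, and taking $t=\sqrt Q$ excludes exponential mixing. Theorem~\ref{T2} is proved.

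For the corollary, consider an integrable flow. Approximating $\omega$ by a closed form with rational periods gives a global cross-section $M$. Its return map $T$ is a transitive Anosov diffeomorphism, and
\[
\dim H^1(X,\RR)=1+\dim\ker\big(T^*-1\,|\,H^1(M,\RR)\big).
\]
If the kernel is trivial, a multiple of $\omega$ has integral periods. The flow then factors onto a rotation flow of the circle and is not mixing.

Conversely, suppose the kernel is nontrivial for some transitive $T$. On the mapping torus choose a closed form $\omega$ near $dt$ whose group of periods is dense. Reparametrize the suspension flow so that $\omega$ equals $1$ on the generator. The new flow is Anosov and preserves $\omega$, so $\ker\omega=E^s\oplus E^u$ and the flow is integrable. The leaves of $\ker\omega$ are not compact, so it is not a constant-time suspension. Hence it is topologically mixing \cite{Pl}, but it is not exponentially mixing. \qed

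\section{Oscillation of $\Delta$: Proof of Propositions~\ref{P1} and~\ref{P2}}

\subsection{The key lemma}
Let $a$ be a letter. Call a finite-dimensional space $V$ of continuous real functions on $[a]$ \emph{admissible} if it contains the constants and none of its other elements is constant on a cylinder. The oscillation $\osc_w$ over a cylinder $[w]\subset[a]$ is then a norm on $V/\RR$. Let $B_w$ be its unit ball, and put
\[
Y_j(u)=\log\frac{\vol B_{[u]_{j+1}}}{\vol B_{[u]_j}}\ge0 .
\]
We say that the time $j$ is \emph{$K$-regular} for $u$ if, for all $\psi\in V$,
\begin{align}
\osc_{w'}\psi&\le K\theta^i\osc_{[u]_j}\psi\quad\text{for all $i$ and all $i$-descendants $w'$ of $[u]_j$},\label{R1}\\
\osc_{[u]_j}\psi&\le K\osc_{[u]_{j+1}}\psi .\label{R2}
\end{align}

\begin{lemma}\label{Lkey}
For every $B>0$ there is $D$ with the following property. For every $\delta>0$ and every letter $a$ there are an admissible space $V$ with $\dim V\le D$ and constants $K>1$, $c>0$ such that, for all large $n$:
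\begin{enumerate}
\item[(a)] If $[w]\subset[a]$ has depth $n$, $|v|=1$ and $u'\in[w]$, then each function $v\cdot\Delta(s,s';\cdot,u')$ is within $e^{-Bn}$ of an element of $V$, uniformly on $[w]$.
\item[(b)] For all $u\in[a]$ outside a set of measure $e^{-cn}$,
\[
\sum_{j<n,\ j\text{ not $K$-regular}}(1+Y_j(u))\le\delta n .
\]
\end{enumerate}
\end{lemma}

It is essential that $D$ does not depend on $\delta$. In cases (D) and (F) the lemma also applies to the time-reversed system, which exchanges pasts and futures.

\subsection{Proof of Proposition~\ref{P2}}
Take $D$ from Lemma~\ref{Lkey} with $B=A+1$. Choose an integer $L\ge2$ with $\theta^L<e^{-A-1}$, and $\delta'>0$ with $L\delta'(1+D\log5)\le\delta/2$. Let $V,K,c$ be given by the lemma for $\delta'$, with $K,c$ common to all letters. Call $u$ \emph{tame} if it satisfies the inequality in (b) with $Ln$ in place of $n$. We discard the words $w$ in which the points that are not tame have $\mu_w^+$-measure above $e^{-cn/2}$. These words have total measure at most $Ce^{-cn/2}$. The number $\ve<\min(1,c/4)$ is chosen last.

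Take a $2$-separated finite subset of the set to be covered. It suffices to bound its size by $e^{\delta n}$. By (a) it gives a family $\Psi\subset V$ of the same size which is $1$-separated for $\osc_w$. Each $\psi\in\Psi$ satisfies $|\int e^{i\psi}d\mu_w^+|\ge e^{-\ve n}$, and has oscillation at most $3e^{-n}$ on every subcylinder of $[w]$ of depth $Ln$.

\smallskip\noindent\emph{Step 1: coherent times.}
Let $E_j$ be conditional expectation on cylinders of depth $j$. For $\psi\in V$ put
\[
f_j=E_je^{i\psi},\qquad H_j=(1-\theta)\sum_{k\ge0}\theta^kE_j|f_{j+k}|^2 .
\]
Then $|f_j|^2\le H_j\le1$ and $H_j>0$. Say that $\psi$ is \emph{coherent} on a cylinder of depth $j$ if $H_j\le(1+\eta)|f_j|^2$ there. We claim that $\eta>0$ can be chosen, depending only on $K,\theta,p_0$, so that the following holds.
\begin{itemize}
\item[$(*)$] If $[u]_j$ satisfies \eqref{R1}, if $\psi,\psi'$ are coherent on it, and if $\osc_{[u]_j}(\psi'-\psi)\le1$, then $\osc_{[u]_j}(\psi'-\psi)\le1/K$.
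\end{itemize}
Suppose the oscillation of $\chi=\psi'-\psi$ lies in $(1/K,1]$, and let $h=e^{i\chi}$. Choose $N$ with $K\theta^N\le1/4$. By \eqref{R1} there are two $N$-descendants on which the values of $\chi$ differ by at least $1/(2K)$. Hence
\[
|E_jh|^2\le1-p_0^{2N}\big(1-\cos\tfrac1{2K}\big)=:(1-\kappa_0)^2 .
\]
Coherence gives $E_j|f_{j+k}-f_{j+k-1}|^2\le E_j|f_{j+k}|^2-|f_j|^2\le C\eta\theta^{-k}|f_j|^2$. Also \eqref{R1} gives $|E_{j+k}h-E_{j+k-1}h|\le K\theta^{k-1}$. By orthogonality of martingale differences,
\[
|E_je^{i\psi'}-f_jE_jh|\le\sum_{k\ge1}K\theta^{k-1}\big(C\eta\theta^{-k}\big)^{1/2}|f_j|\le CK\sqrt\eta\,|f_j| .
\]
If $CK\sqrt\eta<\kappa_0$, this yields $|E_je^{i\psi'}|<|E_je^{i\psi}|$. Exchanging $\psi$ and $\psi'$ yields the opposite inequality. This contradiction proves $(*)$.

\smallskip\noindent\emph{Step 2: a common path.}
We have
\[
E_jH_{j+1}=H_j+\tfrac{1-\theta}\theta\,(H_j-|f_j|^2).
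\]
So $E_jH_{j+1}\ge H_j$ always, and $E_jH_{j+1}\ge e^{\eta'}H_j$ at incoherent times, for some $\eta'=\eta'(\eta,\theta)>0$. Let $Z_j$ count the incoherent times in $[n,j)$. Then $H_je^{-\eta'Z_j}$ is a submartingale. For $\psi\in\Psi$ this gives $\int e^{-\eta'Z_{Ln}}d\mu_w^+\ge H_n\ge e^{-2\ve n}$.

Consequently the tame points with $Z_{Ln}\le3\ve n/\eta'$ have $\mu_w^+$-measure at least
\[
e^{-2\ve n}-e^{-3\ve n}-e^{-cn/2}\ge\tfrac12e^{-2\ve n}.
\]
So a single tame $u$ has this property for at least $\frac12e^{-2\ve n}|\Psi|$ of the phases. Sort these phases by their set of incoherent times along $u$. We obtain a family $\Psi'$ with a common set of at most $3\ve n/\eta'$ incoherent times, and $|\Psi|\le e^{\delta n/4}|\Psi'|$ if $\ve$ is small.

\smallskip\noindent\emph{Step 3: counting.}
Let $N_j$ be the least number of sets of $\osc_{[u]_j}$-diameter at most $1/K$ that cover $\Psi'$. Then $N_n=|\Psi'|$ and $N_{Ln}=1$. If $j$ is regular and coherent, \eqref{R2} and $(*)$ give $N_j\le N_{j+1}$. At every time, comparison of volumes gives $N_j\le5^De^{Y_j}N_{j+1}$. At regular times $Y_j\le D\log K$. Since $u$ is tame,
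\[
\log|\Psi'|\le(1+D\log5)\delta'Ln+\frac{3\ve n}{\eta'}D\log(5K)\le\frac34\delta n
\]
for small $\ve$. Hence $|\Psi|\le e^{\delta n}$. \qed

\subsection{Proof of Proposition~\ref{P1}}
Fix $w$ of depth $n$ and a past $s^*$, the centre of the ball. Words $w'$ that extend $w$ to the left correspond to cylinders of pasts. We use those with $n\le|w'|<2n$.

\smallskip\noindent\emph{Cases {\rm(D)} and {\rm(F)}.}
Let $A_0$ be given by Lemma~\ref{Lqni} below. Apply Lemma~\ref{Lkey} to the reversed system with $B=3A_0$ and $\delta=1/4$, using (b) at time $2n$. Discard a set of words $w$ of exponentially small measure. For the remaining words, all pasts outside a set of exponentially small $\mu^-_w$-measure lie in at least $n/2$ cylinders $w'$ that satisfy \eqref{R1}. Mark the cylinders satisfying \eqref{R1}.

Let $w'$ be marked. By Lemma~\ref{Lqni} and shift invariance, there are $u,u'\in[w]$ such that $\phi=v\cdot\Delta(\cdot,s^*;u,u')$ has oscillation $o\ge e^{-2A_0n}$ on $w'$. By (a), $\phi$ is within $e^{-3A_0n}$ of $V$. If $K\theta^N\le1/8$ and $n$ is large, $\phi$ therefore has oscillation at most $o/4$ on every $N$-descendant of $w'$. Since $|\phi|\ge o/2$ somewhere on $w'$, we have $|\phi|\ge o/4$ on some $N$-descendant. This descendant misses the $d_w^v$-ball of radius $e^{-3A_0n}$ about $s^*$. Lemma~\ref{Lpor} finishes the proof.

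\smallskip\noindent\emph{Case {\rm(E)}.}
For $x=su$ let $\beta(x)$ be the covector $\sum_{k\ge1}(T^{-k})^*d\tau$ at $\pi u$, the inverse branches being selected by $s$. Then
\[
T^*\beta(\sigma x)=\beta(x)+d\tau(\pi x).
\]
Moreover $\Delta(s,s';u,u')$ is a uniformly smooth function of $\pi u$, with differential $\beta(su)-\beta(s'u)$.

The set of $u$ for which $v\cdot\beta(su)$ is independent of $s$ is closed and contains the preimages of its points. So it is empty or equal to $\Sigma^+$. In the second case the local closed forms $v\cdot\sum_k(T^{-k})^*d\tau$, for all choices of inverse branches, agree on the interiors of the rectangles, and hence everywhere. They define a smooth closed form $\beta$ with $T^*\beta-\beta=v\cdot d\tau$, which is excluded.

By compactness there is thus $c>0$ such that $\{v\cdot\beta(su)\}_s$ has diameter at least $4c$ for all $u$ and all unit $v$. Hence, for some $N$ and any given covector, $v\cdot\beta(su)$ stays at distance at least $c$ from that covector once the last $N$ letters of $s$ are suitably fixed.

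Choose $u\in[w]$ with $\pi u$ the centre of the ball in \eqref{ball}. Apply the preceding statement at the left end of $w'$, and push forward at most $n$ times. We find that every $w'$ has an $N$-descendant on which $|v\cdot(\beta(su)-\beta(s^*u))|\ge C^{-1}\Lambda^{-n}$. Second derivatives are bounded, so $d_w^v(s,s^*)\ge C^{-1}\Lambda^{-2n}$ there. Again Lemma~\ref{Lpor} applies. \qed

\begin{lemma}\label{Lqni}
In cases {\rm(D)} and {\rm(F)}, if the system is not integrable, there is $A_0>0$ such that $I_v(w)\ge e^{-A_0|w|}$ for all unit vectors $v$ and all sufficiently long words $w$.
\end{lemma}

\begin{proof}
Otherwise there are unit vectors $v_i$ and words $w_i$ of depth $n_i\to\infty$ with $I_{v_i}(w_i)\le e^{-in_i}$. We drop the index, and call a quantity \emph{negligible} if it is $O(e^{-An})$ along the sequence for every $A$. Let $\alpha$ be the $\RR^\ell$-valued $1$-form that vanishes on $E^s\oplus E^u$ and equals $dt$ on the orbits of $g^t$. It is continuous and invariant under $F_x$ and $g^t$.

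\smallskip\noindent\emph{Step 1: on a small ball, $v\cdot\alpha$ is nearly smooth and exact.}
Shift $w$ so that the origin lies in its middle. By \eqref{ball}, its stable analogue, and H\"older continuity of the local product structure, there is a ball $U\subset X$ of radius $\varrho=e^{-Cn}$ whose points have the form $g^tp(x)$, with $t$ small and $x$ in the shifted cylinder. We may take its centre to be $q_0=p(x^0)$ with $x^0$ in that cylinder.

For $q\in U$ let $G^u(q)$ be the small $t$ with $q\in g^tW^u_{loc}(W^s_{loc}(q_0))$. Define $G^s$ by exchanging $s$ and $u$. Both functions are H\"older and satisfy $G\circ g^t=G+t$. The first is constant on local unstable leaves and the second on local stable leaves. Their difference is a temporal distance over the cylinder, so $|v\cdot(G^u-G^s)|\le I_v(w)$.

The conditional measures of volume on local strong stable and unstable leaves have densities that are uniformly $C^\infty$ along the leaves. See \cite[Theorem~7]{W}; in case (D), apply this to the suspension of $T$ and lift to $X$. Work in smooth coordinates, let $d=\dim X$, and let $\chi$ be a cutoff at scale $\varrho$, supported in $U$ and equal to $1$ on $\frac34U$.

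Every frequency $\xi$ has a component of size at least $|\xi|/C$, throughout $U$, along $W^u$, along $W^s$, or along the orbits of $g^t$. Disintegrate along that foliation and integrate by parts on its leaves. In the stable case, first replace $G^u$ by $G^s$. This gives
\[
|(\chi\,v\cdot G^u)^\wedge(\xi)|\le C_k\varrho^d(1+\varrho|\xi|)^{-k}+CI_v(w)\qquad\text{for every }k .
\]
Let $G$ be the mollification of $\chi\,v\cdot G^u$ at scale $e^{-\sqrt i\,n}$. Then $\|G\|_{C^k}\le C_k\varrho^{-k}$ for every $k$. On $\frac12U$ both $G-v\cdot G^u$ and $G-v\cdot G^s$ are negligible. Interpolating along the three foliations, we see that $dG-v\cdot\alpha$ is negligible on $\frac14U$.

\smallskip\noindent\emph{Step 2: propagation.}
Let $S^u$ be the space of vectors $v'$ for which $v'\cdot\alpha$ is uniformly $C^\infty$ along unstable leaves. Suppose that $v_i'\to v'$. Suppose also that on $\frac14U$ the form $v_i'\cdot\alpha$ differs negligibly from a form $\beta$ whose $C^k$ norm along unstable leaves is at most $e^{C_kn}$, for every $k$. We claim that $v'\in S^u$.

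Fix $z\in\Sigma$. Since $\Sigma$ is mixing, for any large integer $C'$ there are points $x$ with $p(x)\in\frac18U$ and $\sigma^{C'n}x\to z$. Let $\beta_j$ be the push-forwards of $\beta$ along the orbit of $x$. After $O(n)$ steps, $\beta_j$ is defined on all of $W_{\sigma^jx}$ and has $C^k$ norm $e^{O(n)}$, with constants independent of $C'$. Up to time $C'n$ it stays negligibly close to the invariant form $v_i'\cdot\alpha$, so $\|\beta_j\|_0$ is bounded.

Take any $k$ with $\Gamma\lambda^{k-1}<1$. By \eqref{up} with $R=k-1$ and interpolation, there is $N$ with
\[
\|\beta_{j+N}\|_k\le\tfrac12\|\beta_j\|_k+C_k\|\beta_j\|_0 .
\]
So $\|\beta_{C'n}\|_k\le C_k$ if $C'$ is large. In the limit, $v'\cdot\alpha$ has $C^{k-1}$ norm at most $C_k$ on $W_z$. Since $z$ is arbitrary, the claim follows.

\smallskip\noindent\emph{Step 3: conclusion.}
Write $v=v^1+v^2$ with $v^1\in S^u$ and $v^2\perp S^u$. Then $v^2$ is negligible. Otherwise, along a subsequence, Step~2 applies to $v^2/|v^2|$ and $\beta=(dG-v^1\cdot\alpha)/|v^2|$, and produces a unit vector in $S^u$ orthogonal to $S^u$. The same argument applies to the analogous space $S^s$. So, after a negligible change, $v\in S^u\cap S^s$.

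For such $v$, the form $v\cdot\alpha$ is uniformly smooth along all three foliations. The integration by parts of Step~1, at a fixed scale, shows that it is $C^\infty$, with bounds uniform in $v$. By interpolation, $d(v\cdot\alpha)=d(v\cdot\alpha-dG)$ is negligible on $\frac18U$. By invariance it is negligible at the points $p(\sigma^{C'n}x)$ of Step~2. If $v_\infty$ is a limit point of the $v_i$, then $d(v_\infty\cdot\alpha)$ vanishes at every $p(z)$, and hence everywhere.

In case (F) this says that the flow is integrable. In case (D) we have $v_\infty\cdot\alpha=v_\infty\cdot dy-\beta$ for a smooth closed form $\beta$ on $M$, and invariance under $F$ reads $v_\infty\cdot d\tau=T^*\beta-\beta$. Either way we have a contradiction.
\end{proof}

\section{Finite-Dimensional Approximation: Proof of Lemma~\ref{Lkey}}

\subsection{Polynomials in the jets of stable manifolds}
Consider cases (D) and (F), and fix $r\ge1$. Near $q\in X$ choose coordinates $(Y,z)$ with $W^{cu}_{loc}(q)=\{z=0\}$. The $r$-jet at $q$ of a transversal of complementary dimension has the form
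\[
Y=Y(q)+\sum_{1\le|\gamma|\le r}\vartheta_\gamma z^\gamma .
\]
Give the components of $\vartheta_\gamma$ weight $|\gamma|$. Let $\CE_q$ be the space of polynomials in the $\vartheta_\gamma$ of weight at most $r$, viewed as functions on the set of these jets.

This space does not depend on the coordinates. Indeed, new coordinates have the form $(\tilde Y(Y,z),\tilde z)$ with $\tilde z=M(Y,z)z$ and $M$ invertible. Along the transversal, the coefficient of $z^\gamma$ has weight at most $|\gamma|$ in $\tilde Y$, and at most $|\gamma|-1$ in $\tilde z$. By induction on $|\gamma|$, the inverse series $z(\tilde z)$ has the latter property too. So the coefficient of $\tilde z^\gamma$ in $\tilde Y$ has weight at most $|\gamma|$.

Thus $\CE$ is a vector bundle on which $F_x$ and $g^t$ act, and the bundle and the actions are uniformly smooth along unstable leaves. We trivialize it over $W_x$ by a chart $(y,t,z)$ in which the unstable leaf is $\{t=0,z=0\}$ and $g^t$ is translation in $t$. These charts are taken from a family that is compact in the $C^\infty$ topology. Sections over unstable discs are identified with their translates under $g^t$.

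Let $\Theta_q\in\CE_q^*$ be evaluation at the jet of $W^s(q)$. The section $\Theta$ is H\"older and invariant, and $\Theta1=1$. In case (E) we let $\CE$ be the trivial line bundle and $\Theta$ the identity.

\begin{sublemma}\label{Sapp}
For every $k_1$ there is $r$ with the following property. Let $x=su$, let $s'$ be another past, let $|v|=1$, and let $j$ be large. Then there is a section $\xi$ of $\CE$ over $W_{\sigma^jx}$, with uniform bounds in every $C^k$, such that
\[
v\cdot\Delta(s',s;u',u)=(\Theta\xi)\big(e_{\sigma^jx}(\sigma^ju')\big)+O(\theta^{k_1j})\qquad\text{for }u'\in[u]_j .
\]
\end{sublemma}

\begin{proof}
In case (E) the left side is itself uniformly smooth. In the other cases use the chart at $p(\sigma^jx)$. The local unstable leaf $W'$ of $p(\sigma^j(s'u))$ is a uniformly smooth graph $\{(y,t_0(y),\zeta(y))\}$ with $\|\zeta\|_1\le\epsilon:=C\theta^j$. The stable leaf through $(y,0,0)$ is a graph $\{(y+P(y,z),Q(y,z),z)\}$, where $P$ and $Q$ vanish at $z=0$. It meets $g^tW'$ when
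\[
y'=y+P(y,\zeta(y')),\qquad t=Q(y,\zeta(y'))-t_0(y').
\]
Up to sign and an additive constant, $t=t(y)$ is the temporal distance in question.

The iterates $y_0=y$, $y_{i+1}=y+P(y,\zeta(y_i))$ satisfy $y_i-y=O(\epsilon)$ and $y_i-y'=O(\epsilon^{i+1})$. Expand $P,Q$ in $z$ at $0$, and $\zeta,t_0$ at $y$, to order $k_1$. By induction each $y_i-y$ with $i\le k_1$, and finally $t$, agrees up to $O(\epsilon^{k_1})$ with a polynomial in the Taylor coefficients of $P(y,\cdot)$ and $Q(y,\cdot)$. Its weight is bounded in terms of $k_1$. Its coefficients are polynomials in derivatives of $\zeta$ and $t_0$ at $y$, so they are uniformly smooth. This polynomial provides $\xi$.
\end{proof}

\subsection{The space $V$ and the proof of (a)}
Given $B$, choose the following constants in order:
\begin{itemize}
\item $A_1\ge2$ with $\Lambda^{1/A_1}\lambda^{1-1/A_1}\le\lambda^{1/2}$;
\item $k_1$ with $\theta^{k_1/A_1}\le e^{-B-1}$, and the corresponding $r$;
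\item $\Gamma>1$ such that \eqref{up} and \eqref{down} hold for all exterior powers of $\CE$;
\item $R_0\ge1$ with $\Gamma^2\lambda^{R_0/2}\le e^{-B-1}$.
\end{itemize}
Let $D$ be the rank of $\CE$ times the dimension of the space of polynomials of degree at most $R_0$ on an unstable disc.

The components of $\Theta$ may satisfy linear relations with smooth coefficients, and we must factor these out. Let $m_k$ be the largest rank of a $C^k$ subbundle of $\CE$ contained in $\ker\Theta$, over any nonempty open subset of any unstable leaf. The sequence $m_k$ is non-increasing, so it equals a constant $m$ for $k\ge k_0$. Fix $k>\max(k_0,R_0)$. Further lower bounds on $k$, depending only on $\delta$ and the constants above, are imposed in Section~6.4.

Take such a $C^k$ subbundle of rank $m$ over a small disc $U$, with frame $\mathbf n_1,\dots,\mathbf n_m$. Put $\Omega=\mathbf n_1\wedge\dots\wedge\mathbf n_m$, with $\Omega=1$ if $m=0$. After shrinking $U$, complete the frame to a frame of $\CE$ by smooth sections $\mathbf e_1=1,\mathbf e_2,\dots$. Let $\mathcal V$ be the space of combinations of the $\mathbf e_i$ whose coefficients are polynomials of degree at most $R_0$ in a coordinate system on $U$.

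Push all these objects forward along a symbolic orbit that codes the centre of $U$ for a long time and then reaches the letter $a$. The image of $U$ contains a large unstable disc about the final point. So we may assume that there is a past $s_a$ such that a compact part of $U$ contains a translate of $W_{s_au}$ for every $u\in[a]$. (In case (E), $m=0$ and we simply take for $U$ a coordinate neighbourhood of these discs.) Define
\[
\psi_\xi(u)=(\Theta\xi)(p(s_au)),\qquad V=\{\psi_\xi:\xi\in\mathcal V\}.
\]
If $\psi_\xi$ vanishes on a cylinder, then $\Theta\xi$ vanishes on an open set, by \eqref{ball}. By maximality of $m$, $\xi\wedge\Omega$ vanishes there, so $\xi=0$. Hence $V$ is admissible and $\dim V\le D$.

\begin{proof}[Proof of Lemma~\ref{Lkey}(a)]
By additivity it suffices to treat $v\cdot\Delta(s',s_a;\cdot,u)$ with $u\in[w]$. Let $j=\lfloor n/A_1\rfloor$, and let $\xi^\circ$ be the section given by Sublemma~\ref{Sapp}. By \eqref{down}, its $R_0$-jet pulls back to a jet of size at most $C(\Gamma\Lambda^{R_0})^j$ at $p(s_au)$. That jet is the jet of a section $\xi+\mathbf n$ of comparable $C^k$ norm, where $\xi\in\mathcal V$ and $\mathbf n$ is a polynomial combination of the $\mathbf n_i$.

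The push-forward of $\xi+\mathbf n$ has the same $R_0$-jet as $\xi^\circ$, and by \eqref{up} its $C^{R_0+1}$ norm is at most $C(\Gamma^2\Lambda^{R_0})^j$. The image of $[w]$ lies within $C\lambda^{n-j}$ of the centre. There the two sections differ by at most
\[
C\Gamma^{2n}(\Lambda^j\lambda^{n-j})^{R_0}\le Ce^{-(B+1)n}.
\]
Since $\Theta\mathbf n=0$, the function $\psi_\xi$ is the required approximation.
\end{proof}

\subsection{Sublemmas for (b)}
Given $u\in[a]$, let $x=s_au$. Let $\xi_j$ and $\Omega_j$ be the push-forwards of $\xi\in\mathcal V$ and of $\Omega$ to $W_{\sigma^jx}$, and put $\omega_j=\xi_j\wedge\Omega_j$. On $[u]_j$ the function $\psi_\xi$ is represented by $\Theta\xi_j$. Contraction with $\Theta$ gives
\begin{equation}\label{contr}
\iota_\Theta\omega_j=(\Theta\xi_j)\,\Omega_j .
\end{equation}
At each point of $U$ the $R_0$-jet of $\xi\wedge\Omega$ determines $\xi\in\mathcal V$. So $|J^{R_0}\omega_0|$ and $\|\omega_0\|_k$ are norms on $\mathcal V$, comparable to a fixed norm uniformly in $u$.

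The first sublemma says that a finite jet controls the $C^k$ norm at most times. The factor $1/R$ in its conclusion will offset the loss $\Lambda^R$ per step in \eqref{down}.

\begin{sublemma}\label{Sdet}
For every $\delta_1>0$ there is $R_1=R_1(\delta_1)$, depending otherwise only on $D,R_0,\Gamma,\lambda,\Lambda$, with the following property. Let $k>R_1$ and $C_0>0$. Then there is $K_1$ such that the following holds for all large $n$. Let $\mathcal V'$ be any space, of dimension at most $D$, of $C^k$ sections of an exterior power of $\CE$ over some $W_x$, on which $\|\phi\|_k\le C_0|J^{R_0}\phi|$. Then there is $R\in[R_0,R_1]$ such that
\begin{equation}\label{good1}
\|\phi_j\|_k\le K_1|J^R\phi_j|\quad\text{for all }\phi\in\mathcal V'
\end{equation}
holds for all but $\delta_1n/R$ of the times $j<n$.
\end{sublemma}

\begin{proof}
Take $N$ large, in particular so that $Q:=2C_k\Gamma^N\le(2\Gamma)^N$. Let $\mathcal B_j=\{\phi\in\mathcal V':\|\phi_j\|_k\le1\}$. By \eqref{up}, $\mathcal B_j\subset Q\mathcal B_{j+N}$, so
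\[
X_j:=\log\frac{\vol(Q\mathcal B_{j+N})}{\vol\mathcal B_j}\ge0 .
\]
By \eqref{down}, $\mathcal B_j\subset C(\Gamma\Lambda^{R_0})^j\mathcal B_0$. Telescoping gives $\sum_{j<n}X_j\le C_2Nn$ for large $n$, where $C_2=1+D\log(2\Gamma^2\Lambda^{R_0})$.

For $1\le R<k$ call $j$ \emph{$R$-bad} if some $\phi$ has $\|\phi_j\|_k=1$ and $|J^R\phi_j|<\lambda^{RN}$. Then \eqref{up} shows that the convex set $Q\mathcal B_{j+N}$ contains $\pm\lambda^{-RN}\phi$ as well as $\mathcal B_j$. So it contains at least $\lambda^{-RN}/4$ translates of $\frac12\mathcal B_j$ with disjoint interiors. For large $N$ this gives $X_j\ge\frac12RN|\log\lambda|$. Therefore
\[
\sum_{1\le R<k}\#\{j<n:j\text{ is $R$-bad}\}\le\sum_{j<n}\frac{2X_j}{N|\log\lambda|}\le\frac{2C_2}{|\log\lambda|}\,n .
\]
The harmonic series diverges, so we can choose $R_1$ with $\delta_1\sum_{R=R_0}^{R_1}1/R>2C_2/|\log\lambda|$. For some $R$ in this range there are then at most $\delta_1n/R$ times that are $R$-bad. Take $K_1=\lambda^{-R_1N}$.
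\end{proof}

\begin{sublemma}\label{Sthick}
Given $K_1$, $N_0$ and $R<k$, there is $c>0$ with the following property. If $x=su$ and a section $\phi$ over $W_x$ satisfies $\|\phi\|_k\le K_1|J^R\phi|$, then $|\phi|\ge c\|\phi\|_k$ on some ball of radius $c$ contained in $e_x([u]_{N_0})$.
\end{sublemma}

\begin{proof}
Normalize $\|\phi\|_k=1$. For a fixed large $N\ge N_0$, the $R$-jet of $\phi$ has size at least $1/(2K_1)$ at every point of $e_x([u]_N)$. By \eqref{ball} this set contains a ball of fixed radius. Interpolation between $C^0$ and $C^{R+1}$ bounds $\sup|\phi|$ from below on the concentric ball of half the radius. Since $\phi$ is Lipschitz, the claim follows.
\end{proof}

\begin{sublemma}\label{Srel}
Let $\delta_2>0$ and $k>R_1(\delta_2/4)$. There are $K_2,c>0$ such that, for large $n$ and all $u\in[a]$ outside a set of measure $e^{-cn}$,
\begin{equation}\label{good2}
\|\Omega_j\|_k\le K_2|\Omega_j(0)|
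\end{equation}
holds for all but $\delta_2n$ of the times $j<n$.
\end{sublemma}

\begin{proof}
Apply Sublemma~\ref{Sdet} to the line spanned by $\Omega_0$, and write $R'=R_1(\delta_2/4)$. For every $u$, all but $\delta_2n/4$ of the times $j<n$ are \emph{moderate}, meaning that $\|\Omega_j\|_k\le K_1|J^{R'}\Omega_j|$. Mark a cylinder of depth $j$ if $j$ is moderate for at least one of its points.

By Sublemma~\ref{Sthick}, the image of a marked cylinder contains a ball of fixed radius on which $|\Omega_j|\ge c\|\Omega_j\|_k$. Choose an $N$-descendant whose image contains the centre of this ball, with $N$ large and fixed. For each point of this descendant, the disc at time $j+N$ pulls back into a translate of the ball. So $\|\Omega_{j+N}\|_k\le C|\Omega_{j+N}(0)|$ for all its points. By \eqref{up} and \eqref{down}, this ratio grows by at most $C\Gamma^{2i}$ in the next $i$ steps.

Cut time into blocks of length $H\ge N$. Call a block \emph{successful} for $u$ if $u$ lies in the chosen descendant of a marked cylinder whose depth belongs to the block. In that case \eqref{good2} holds, with $K_2=K_2(H)$, throughout the next block but one.

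Suppose \eqref{good2} fails at more than $\delta_2n$ times. Then at least $3\delta_2n/(4H)$ complete blocks in $[0,n)$ are unsuccessful, and they contain at least $\delta_2n/2$ moderate times. For a given collection of blocks, Lemma~\ref{Lpor} bounds the measure of this event by $(1-p_0^N)^{\delta_2n/(2N)}$. There are at most $2^{n/H}$ collections. Since $N$ does not depend on $H$, it suffices to take $H$ large.
\end{proof}

Call $j$ \emph{good} if \eqref{good2} holds and \eqref{good1} holds for $\mathcal V'=\{\omega_0:\xi\in\mathcal V\}$. Put
\[
|\xi|_j=|J^R\omega_j|/|\Omega_j(0)| .
\]

\begin{sublemma}\label{Scomp}
There are $N_1$ and $C$, independent of $u$ and $j$, such that at every good time $j$, for every $\xi\in\mathcal V$ and every $i$-descendant $w'$ of $[u]_{j+N_1}$,
\[
\osc_{w'}\psi_\xi\le C\theta^i|\xi|_j,\qquad|\xi|_j\le C\sup_{[u]_{j+N_1}}|\psi_\xi| .
\]
\end{sublemma}

\begin{proof}
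Rescale $\Omega$ and $\xi$ so that $|\Omega_j(0)|=|J^R\omega_j|=1$. Then $\Omega_j$ and $\omega_j$ are bounded in $C^k$. So $|\Omega_j|\ge1/2$ on a fixed ball about the centre, which contains the image of $[u]_{j+N_1}$ if $N_1$ is large. By \eqref{contr}, $\Theta\xi_j$ has bounded H\"older norm on this ball. This gives the first inequality.

Suppose the second fails along a sequence of such data, so that the supremum tends to $0$. By Sublemma~\ref{Sthick}, the image of $[u]_{j+N_1}$ contains a ball of fixed radius on which $|\omega_j|\ge c$. Pass to a subsequence along which the charts and these balls converge, and $\omega_j$ converges in $C^{k-1}$.

The limit is a nowhere vanishing decomposable $C^{k-1}$ section $\omega$ of $\bigwedge^{m+1}\CE$ over a ball in an unstable leaf. By \eqref{contr} and continuity of $\Theta$, it satisfies $\iota_\Theta\omega=0$. It therefore defines a $C^{k-1}$ subbundle of rank $m+1$ contained in $\ker\Theta$. This contradicts $m_{k-1}=m$.
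\end{proof}

\subsection{Proof of Lemma~\ref{Lkey}(b)}
We may assume $\delta<1$. Put
\[
C_*=1+D+D\log(\Gamma^2\Lambda),\qquad\delta_1=\frac\delta{10C_*},\qquad\delta_2=\frac{\delta_1}{R_1(\delta_1)} .
\]
These numbers do not depend on $k$. So we may require that $k$ exceed $R_1(\delta_1)$ and $R_1(\delta_2/4)$.

Apply Sublemmas~\ref{Sdet} and~\ref{Srel} with $2n$ in place of $n$. For $u$ outside a set of exponentially small measure there is $R\in[R_0,R_1(\delta_1)]$ such that at most $4\delta_1n/R$ times in $[0,2n)$ are not good. In particular there is a good time in $[n,2n)$. All constants below can be taken uniform over the finitely many values of $R$.

Represent $V/\RR$ by the functions $\psi_\xi$ that vanish at $u$, and write $o_j=\osc_{[u]_j}\psi_\xi$. By Sublemma~\ref{Scomp}, $o_{j+N_1}$ is comparable to $|\xi|_j$ at good times. Let $j<j'$ be consecutive good times and $t=j'-j$. By \eqref{down} and the bound $|\Omega_{j'}(0)|\le\Gamma^t|\Omega_j(0)|$,
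\begin{equation}\label{gap}
o_{j+N_1}\le K_3(\Gamma^2\Lambda^R)^t\,o_{j'+N_1}
\end{equation}
for a constant $K_3$. Put $H=\max(2,\log K_3)$.

If $t\le H$, then \eqref{gap} and Sublemma~\ref{Scomp} show that all times in $[j+N_1,j'+N_1)$ are $K$-regular, for a fixed $K$. If $t>H$, then \eqref{gap} gives
\[
\sum_{i=j+N_1}^{j'+N_1-1}(1+Y_i)\le t+D\log K_3+Dt\log(\Gamma^2\Lambda^R)\le C_*Rt ,
\]
and the interval $(j,j')$ contains $t-1\ge t/2$ times that are not good.

Finally let $j'$ be the first good time. Since $R\ge R_0$, we have $o_0\le C|\xi|_0$. The same computation bounds the contribution of $[0,j'+N_1)$ by $C_*Rj'+O(1)$. Adding these contributions,
\[
\sum_{j<n,\ j\text{ not $K$-regular}}(1+Y_j)\le2C_*R\cdot\frac{4\delta_1n}R+O(1)\le\delta n
\]
for large $n$. \qed

\end{document}
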